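\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
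\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The average number of rational points]{The average number of rational points on hyperelliptic curves with five fixed branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 11D45, 14G05, 14G12}
\keywords{Rational point, descent, hyperelliptic curve, Hasse principle, Kummer variety}

\begin{abstract}
Fix a separable integral binary form $h$ of degree at least~$5$, and let $f$ run over the integral binary forms of height at most~$X$ and of a given larger degree of the same parity. We prove that the average number of rational points on $y^2=hf$, not counting those with $h=0$, is asymptotic to $\gamma X^{-1/2}$ for an explicit $\gamma>0$. This confirms, for these families, the prediction of a heuristic of Stoll. The result is unconditional and counts points of all heights. It implies that if $h$ has no rational zero, then $100\%$ of the everywhere locally soluble members violate the Hasse principle. We treat cyclic covers of any prime degree~$p$; three fixed branch points suffice when $p\ge5$. We also show that almost all hypersurface sections of large degree of the Kummer variety of a geometrically simple abelian variety have no rational point.
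\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

By Faltings's theorem~\cite{Fal83}, a curve of genus at least~$2$ over~$\Q$ has finitely many rational points. Much more is expected of a typical curve: in a family with many parameters, almost every member should have only the rational points that the family forces on it. Poonen and Voloch conjectured this for plane curves of degree at least~$4$, and more generally for hypersurfaces of general type \cite[Conjecture~2.2(i)]{PV04}.

Stoll made the expectation quantitative. He conjectured that the average number of rational points on $y^2=F(x,z)$, as $F$ runs over the integral sextic forms with coefficients bounded by~$X$, is asymptotic to $\gamma X^{-1/2}$, where $\gamma$ is an explicit sum over $\PP^1(\Q)$ \cite[Conjecture~1]{Sto09}. His heuristic applies equally to other linear families of cyclic covers. He proved the lower bound, and showed that the points of height up to $X^{6/5-\eps}$ make the predicted contribution. What is missing is an estimate for the very large points.

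The main unconditional results in this direction come from the average sizes of Selmer groups and Selmer sets. Bhargava~\cite{Bha13} showed that the proportion of hyperelliptic curves of genus~$g$ without a rational point tends to~$1$ as $g\to\infty$; see also~\cite{BGW17}. Similar statements hold for curves with a marked point \cite{PS14,SW18}. These methods do not give density~$1$ for any fixed~$g$. For the quadratic twists of a single hyperelliptic curve, Granville~\cite{Gra07} obtained strong upper bounds under the $abc$ conjecture.

\subsection{Goal of this paper}

Our goal is to prove the predicted asymptotic formula for the linear families in which a few of the branch points are held fixed.

Let $p$ be a prime. Let $\kappa$ be the least integer with $\kappa(1-1/p)>2$, so
\[
 \kappa=5 \text{ if } p=2,\qquad \kappa=4 \text{ if } p=3,\qquad \kappa=3 \text{ if } p\ge5 .
\]
Let $\mu$ be the number of $p$th roots of unity in~$\Q$. Fix a separable form $h\in\Z[x,z]$ of degree $k\ge\kappa$, and an integer $n\ge k$ with $p\mid k+n$. Let $\calF(X)$ be the set of forms $f\in\Z[x,z]$ of degree~$n$, with coefficients in $[-X,X]$, such that $hf$ is separable. Each such $f$ defines a smooth projective curve
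\[
 C_f\colon\quad y^p=h(x,z)\,f(x,z)
\]
of genus $(p-1)(k+n-2)/2$ in a weighted projective plane. Call a point of~$C_f$ \defi{nontrivial} if $h$ does not vanish at it.

Suppose that $P=(a:b)$, where $a$ and $b$ are coprime integers with $h(a,b)\neq0$. Let $e(P)$ be the least positive integer such that $e(P)\,|h(a,b)|$ is a $p$th power. Define
\begin{equation}\label{E:gamma}
 \gamma_P=\frac{1}{2^{n+1}\,p\,e(P)^{1/p}}\int_{[-1,1]^{n+1}}\Bigl|\sum_{i=0}^n u_ia^ib^{n-i}\Bigr|^{-1+1/p}\,du,
 \qquad
 \gamma=\sum_P\gamma_P ,
\end{equation}
where the sum is over all such $P\in\PP^1(\Q)$. Its terms are positive, and we will see that it converges.

\begin{theorem}\label{T:main}
Let $\sigma=\min\{1,(n-k+1)/\kappa\}$. There exists $\delta>0$ such that the following hold for every $\eps>0$, as $X\to\infty$.
\begin{enumerate}[\upshape (a)]
\item The average over $f\in\calF(X)$ of the number of nontrivial rational points on~$C_f$ is
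\[
 \gamma X^{-1+1/p}+O\bigl(X^{-1+1/p-\delta}+X^{-\sigma+\eps}\bigr).
\]
\item The proportion of $f\in\calF(X)$ for which $C_f$ has a nontrivial rational point is
\[
 \frac{\gamma}{\mu}X^{-1+1/p}+O\bigl(X^{-1+1/p-\delta}+X^{-\sigma+\eps}\bigr).
\]
\end{enumerate}
In particular, both quantities tend to~$0$. If $n\ge k+2$, then $\sigma>1-1/p$, so both statements are asymptotic formulas with a power-saving error term.
\end{theorem}

For $p=2$, the condition $n\ge k+2$ just says that $\deg f>\deg h$. We know of no earlier unconditional proof of such a formula for a non-isotrivial linear family of curves of genus at least~$2$.

The theorem has the following consequences.

\begin{corollary}\label{C:Hasse}
Suppose that $h$ has no zero in $\PP^1(\Q)$. Then a positive proportion of the curves~$C_f$ are everywhere locally soluble, and $100\%$ of these violate the Hasse principle.
\end{corollary}

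\begin{corollary}\label{C:reducible}
Fix integers $g$ and $k$ with $5\le k\le g$. Order by height the separable forms $F\in\Z[x,z]$ of degree $2g+2$ that have a factor of degree~$k$ over~$\Q$. For $100\%$ of them, every rational point on $y^2=F(x,z)$ is a Weierstrass point. If the factor is required to be irreducible, then $100\%$ of the curves have no rational point.
\end{corollary}

The curves in Corollary~\ref{C:reducible} are Zariski dense in the moduli space of hyperelliptic curves of genus~$g$.

The same method proves the analogue of the Poonen--Voloch conjecture in which projective space is replaced by a Kummer variety.

\begin{theorem}\label{T:Kummer}
Let $A$ be a geometrically simple abelian variety of dimension at least~$2$ over~$\Q$. Fix an embedding of $V=A/\{\pm1\}$ in $\PP^N_\Q$. Let $m$ be such that the image of $A[2]$ is the common zero set on~$V$ of some forms of degree~$m$ over~$\Q$. Among the integral forms of degree~$m$ with coefficients in $[-X,X]$, the proportion that vanish at a point of $V(\Q)$ is $O(X^{-1/2+\eps})$.
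\end{theorem}

The hypothesis on~$m$ holds for all large~$m$, and for all $m\ge3$ if $V$ is a Kummer quartic surface.

The large points in Theorem~\ref{T:main} are handled in two steps, neither of which bounds their heights.
\begin{itemize}
\item We group the forms $f$ by their class modulo~$h$. The resultant of $h$ and~$f$ is constant on a class, so one descent serves all the curves in it. This shows that the rational points on all these curves together have only $O(X^\eps)$ images in~$\PP^1$.
\item A class is a union of long arithmetic progressions. A second descent, applied to short patterns in these progressions, shows that a given large point of~$\PP^1$ lifts to few curves in the class.
\end{itemize}

\begin{remark}
The descent in the first step is the one used by Darmon and Granville~\cite{DG95} for the equation $z^m=F(x,y)$, and by Colliot-Th\'el\`ene, Skorobogatov, and Swinnerton-Dyer~\cite{CSS97} for pencils with double fibres. The second step adapts the method of Bombieri, Granville, and Pintz~\cite{BGP92} for counting squares in an arithmetic progression. Our count of small points follows \cite[\S3]{Sto09}.
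\end{remark}

\begin{remark}
The hypothesis $k\ge\kappa$ is what gives the covering curves genus at least~$2$. Our method therefore does not reach the case $k=0$, and we do not prove Stoll's original conjecture on the family of all sextics.
\end{remark}

\subsection{Road map}

Section~\ref{S:notation} fixes notation. Section~\ref{S:descent} states the two Diophantine theorems that we use and derives the descent bound needed in both steps above. Sections \ref{S:small} and~\ref{S:large} count the small and the large points. Section~\ref{S:proofs} combines these counts to prove Theorem~\ref{T:main} and its corollaries. Section~\ref{S:Kummer} treats Kummer varieties, and Section~\ref{S:examples} gives examples.

\section{Notation}\label{S:notation}

The height $H(f)$ of an integral form~$f$ is the largest absolute value of a coefficient. For each $P\in\PP^1(\Q)$, fix coprime integer coordinates $(a,b)$, and write $H(P)=\max\{|a|,|b|\}$ and $f(P)=f(a,b)$. For each positive integer~$H$, there are $O(H)$ points of height exactly~$H$.

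Throughout, $X$ is a large real number and $\eps$ is an arbitrarily small positive number. Implied constants may depend on~$\eps$ and on the fixed data: $p$, $h$, and $n$, or the data of Theorem~\ref{T:Kummer}. If $R$ is a nonzero integer with $\omega(R)$ distinct prime factors, and $c\ge1$ is fixed, then
\begin{equation}\label{E:divisor}
 c^{\omega(R)}\ll|R|^\eps .
\end{equation}

Let $\Z[x,z]_n$ be the group of integral forms of degree~$n$, and let $\calB(X)$ be the set of its elements of height at most~$X$. The complement of $\calF(X)$ in $\calB(X)$ lies in the hypersurface on which the discriminant of $hf$ vanishes. Hence
\begin{equation}\label{E:size}
 \#\bigl(\calB(X)-\calF(X)\bigr)\ll X^n,\qquad \#\calF(X)=(2X)^{n+1}+O(X^n).
\end{equation}
The set that we have to count is
\[
 \calP(X)=\bigl\{(f,P)\in\calF(X)\times\PP^1(\Q): h(P)f(P)\in\Q^{\times p}\bigr\}.
\]

Let $K$ be a number field, and let $S$ be a finite set of places of~$K$ containing the archimedean places. Define
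\[
 K(S,p)=\{u\in K^\times/K^{\times p}: p\mid v(u)\text{ for all }v\notin S\}.
\]
This group is an extension of the $p$-torsion of the $S$-class group by the group of $S$-units modulo $p$th powers, so
\begin{equation}\label{E:KSp}
 \dim_{\F_p}K(S,p)\le\#S+\dim_{\F_p}\Cl(K)[p].
\end{equation}

\section{A uniform descent bound}\label{S:descent}

\subsection{Uniform Mordell--Lang}

Theorem~\ref{T:main} uses only the first of the following two results.

\begin{theorem}[Dimitrov--Gao--Habegger {\cite[Theorem~1.1]{DGH21}}]\label{T:DGH}
For every $g\ge2$ and every number field~$K$, there is a constant~$c$ such that each smooth, projective, geometrically integral curve~$Y$ of genus~$g$ over~$K$ satisfies
\[
 \#Y(K)\le c^{\,1+\rk(\Jac Y)(K)}.
\]
\end{theorem}

A \defi{coset} in an abelian variety is a translate of an abelian subvariety.

\begin{theorem}[Gao--Ge--K\"uhne {\cite[Theorem~1.1]{GGK21}}]\label{T:GGK}
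Let $A$ be an abelian variety over~$\Qbar$ with an ample line bundle~$\calL$. Let $W\subseteq A$ be an irreducible closed subvariety, and let $\Gamma\subseteq A(\Qbar)$ be a subgroup of finite rank. Then $W(\Qbar)\cap\Gamma$ is covered by at most $c^{\,1+\rk\Gamma}$ cosets contained in~$W$, where $c$ depends only on $\dim A$ and $\deg_\calL W$.
\end{theorem}

\subsection{Generalized Fermat curves}

The next proposition is a quantitative form of a special case of the finiteness theorem in~\cite{DG95}.

\begin{proposition}\label{P:descent}
Let $K$ be a number field containing a primitive $p$th root of unity~$\zeta$. There is a constant $c=c(K,p)$ with the following property. Let $S$ be a finite set of places of~$K$ containing the archimedean places and the places above~$p$. Let $L_1,\dots,L_\kappa$ be binary linear forms with $S$-integral coefficients such that $\det(L_i,L_j)$ is an $S$-unit whenever $i\ne j$. Then there are at most $c^{\#S}$ points $P\in\PP^1(K)$ such that no $L_i$ vanishes at~$P$ and
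\[
 (L_i/L_1)(P)\in K(S,p)\qquad\text{for } i=2,\dots,\kappa .
\]
\end{proposition}

\begin{proof}
By~\eqref{E:KSp}, it suffices to fix $u_2,\dots,u_\kappa\in K^\times$ with classes in $K(S,p)$, and to count the points~$P$ with $(L_i/L_1)(P)\in u_iK^{\times p}$ for all~$i$. Let $Y$ be the smooth projective curve whose function field is obtained from $K(\PP^1)$ by adjoining a $p$th root of each function $L_i/(u_iL_1)$. These functions are independent modulo $p$th powers over~$\overline K$, so $Y$ is geometrically integral and $Y\to\PP^1$ is Galois with group $G\simeq(\Z/p\Z)^{\kappa-1}$. The cover is branched exactly at the zeros of the~$L_i$, with ramification index~$p$. Thus the genus~$g$ of~$Y$ satisfies
\[
 2g-2=p^{\kappa-1}\bigl(\kappa(1-1/p)-2\bigr)>0 .
\]
Every point that we are counting lifts to $Y(K)$. By Theorem~\ref{T:DGH}, it remains to prove that $\rk(\Jac Y)(K)=O(\#S)$, with a constant depending only on $K$ and~$p$.

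Decomposing the differentials on~$Y$ under~$G$ shows that $\Jac Y$ is $K$-isogenous to the product of the Jacobians of the quotients of~$Y$ by the subgroups of index~$p$ in~$G$. Let $J$ be one of these Jacobians. The corresponding quotient has an equation
\[
 y^p=u\prod_{i=2}^\kappa(L_i/L_1)^{a_i},
\]
where the class of $u$ lies in $K(S,p)$. It has $t$ branch points for some $t$ with $2\le t\le\kappa$, and they are $K$-rational. At a place $v\notin S$, the branch points remain distinct, $p$ is a unit, and we can scale $y$ to make $u$ a unit. So $J$ has good reduction outside~$S$.

We now apply the usual descent for cyclic covers (see~\cite{PSc97}). The ring $\Z[\zeta]$ acts on~$J$. The kernel of $1-\zeta$ has order $p^{t-2}$ and is generated by differences of ramification points, so it is isomorphic to $\mu_p^{t-2}$ over~$K$. The connecting homomorphism of the isogeny $1-\zeta$ takes values in the classes unramified outside~$S$, and hence gives an injection
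\[
 J(K)/(1-\zeta)J(K)\hookrightarrow K(S,p)^{t-2}.
\]
Therefore $\rk J(K)\le(p-1)(\kappa-2)\dim_{\F_p}K(S,p)$, and \eqref{E:KSp} completes the proof.
\end{proof}

\begin{corollary}\label{C:pattern}
Let $0=j_1<j_2<\dots<j_\kappa<D$ be integers. The number of $t\in\Q^\times$ such that $(t+j_i)/t\in\Q^{\times p}$ for all~$i$ is $O(D^\eps)$, uniformly in the~$j_i$.
\end{corollary}

\begin{proof}
Take $K=\Q(\zeta)$ and $L_i=x+j_iz$. Let $S$ consist of the archimedean places and the places dividing $p\prod_{i<l}(j_l-j_i)$. Apply Proposition~\ref{P:descent} to the points $(t:1)$, and use~\eqref{E:divisor}.
\end{proof}

\section{Small points}\label{S:small}

In this section we fix $P=(a:b)\in\PP^1(\Q)$ and write $H=H(P)$. For $v\in\Z$, let $\nu(v)$ be the number of $f\in\calB(X)$ with $f(P)=v$.

Identify real forms of degree~$n$ with vectors $u\in\R^{n+1}$. Let $\Delta$ be the Euclidean length of $(a^n,a^{n-1}b,\dots,b^n)$, so $\Delta\ge H^n$. Define
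\[
 \rho(t)=\Delta^{-1}\vol_n\{u\in[-1,1]^{n+1}:u(P)=t\}.
\]
Then $\rho$ is the density of the pushforward under $u\mapsto u(P)$ of Lebesgue measure on the cube. It is even, it is $O(H^{-n})$, and it vanishes for $|t|>(n+1)H^n$. By Brunn's concavity theorem, it is nonincreasing on $[0,\infty)$.

\begin{lemma}\label{L:lattice}\hfill
\begin{enumerate}[\upshape (a)]
\item If $H\le2X$, then $\nu(v)=X^n\rho(v/X)+O\bigl((X/H)^{n-1}\bigr)$.
\item If $H>2X$, then $\nu(v)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $(a^n,\dots,b^n)$ is primitive. So the integral forms with $f(P)=v$ form a translate of a lattice~$\Lambda$ of rank~$n$ and covolume~$\Delta$. By Gauss's lemma, $\Lambda=(bx-az)\,\Z[x,z]_{n-1}$.
\begin{enumerate}[\upshape (a)]
\item The lattice $\Lambda$ has a fundamental parallelepiped of diameter $O(H)$. We are counting points of a translate of~$\Lambda$ in a convex set of diameter $O(X)$ and volume $\Delta X^n\rho(v/X)$. The parallelepipeds that meet the boundary of this set have total volume $O(HX^{n-1})$. Dividing by~$\Delta$ gives the result.
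\item Here $a$ and $b$ are nonzero. In a nonzero element of~$\Lambda$, the first nonzero coefficient is divisible by~$b$, and the last is divisible by~$a$. Such an element has height at least $H>2X$, so it is not a difference of elements of~$\calB(X)$.\qedhere
\end{enumerate}
\end{proof}

Put $\lambda=n(1-1/p)$. Since $n\ge\kappa$, we have $\lambda>2$. Let $N_P(X)$ be the number of $f\in\calB(X)$ with $h(P)f(P)\in\Q^{\times p}$.

\begin{proposition}\label{P:small}
Suppose that $h(P)\ne0$. Then $\gamma_P\ll H^{-\lambda}$. If $H\le2X$, then
\[
 \mu N_P(X)=2^{n+1}\gamma_PX^{n+1/p}+O(X^n)
 \qquad\text{and}\qquad
 N_P(X)\ll X^{n+1/p}H^{-\lambda}.
\]
The implied constants do not depend on~$P$. In particular, the series in~\eqref{E:gamma} converges.
\end{proposition}

\begin{proof}
Write $e=e(P)$. By the definition of~$\rho$,
\[
 2^{n+1}\gamma_P=\frac{2}{p\,e^{1/p}}\int_0^\infty\rho(t)\,t^{-1+1/p}\,dt\ll H^{-n}H^{n/p}=H^{-\lambda}.
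\]

The integers $v$ with $h(P)v\in\Q^{\times p}$ are those of the form $\pm ew^p$ with $w\ge1$, where both signs occur if $p$ is odd, and only the sign of $h(P)$ occurs if $p=2$. Since $\nu$ is even,
\[
 \mu N_P(X)=2\sum_{w\ge1}\nu(ew^p).
\]
Both $\nu(ew^p)$ and $\rho(ew^p/X)$ vanish unless $w\ll(XH^n)^{1/p}$. Monotonicity of~$\rho$ gives
\[
 2\sum_{w\ge1}\rho(ew^p/X)=2\int_0^\infty\rho(ew^p/X)\,dw+O(H^{-n})=2^{n+1}\gamma_PX^{1/p}+O(H^{-n}).
\]
So Lemma~\ref{L:lattice}(a) yields
\[
 \mu N_P(X)=2^{n+1}\gamma_PX^{n+1/p}+O\bigl(X^nH^{-n}+X^{n-1+1/p}H^{1-\lambda}\bigr).
\]
The error term is $O(X^n)$. Since $H\le2X$, it is also $O(X^{n+1/p}H^{-\lambda})$.
\end{proof}

\section{Large points}\label{S:large}

Put $s=n-k+1$, so $\sigma=\min\{1,s/\kappa\}$. The subgroup $h\,\Z[x,z]_{n-k}$ of $\Z[x,z]_n$ has rank~$s$. By a \defi{class} we mean a nonempty intersection of $\calF(X)$ with a coset of this subgroup. The quotient group is finitely generated of rank~$k$ and does not depend on~$X$, so there are $O(X^k)$ classes.

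\subsection{The points that occur in a class}

\begin{lemma}\label{L:few points}
For each class, there are only $O(X^\eps)$ points $P\in\PP^1(\Q)$ such that $(f,P)\in\calP(X)$ for some $f$ in the class. The implied constant does not depend on the class.
\end{lemma}

\begin{proof}
Let $K$ be the splitting field of~$h$ over $\Q(\zeta)$. Write $h=c_0L_1\cdots L_k$, where $c_0\in K^\times$ and the $L_i$ are linear forms over the ring of integers of~$K$. Let $S_0$ consist of the archimedean places, the places above~$p$, and the places at which $c_0$ or some $\det(L_i,L_j)$ with $i\ne j$ is not a unit.

The resultant $R=\Res(h,f)$ depends only on the values of~$f$ at the zeros of~$h$, so it is constant on the class. It is a nonzero integer, and $|R|\ll X^k$. Let $S$ be the union of $S_0$ and the set of places dividing~$R$.

Suppose that $f$ is in the class and $(f,P)\in\calP(X)$. Let $v\notin S$. The forms $h$ and~$f$ have no common zero modulo~$v$, so at least one of $h(P)$ and $f(P)$ is a $v$-adic unit. Their product is a nonzero $p$th power, so $p\mid v(h(P))$. The forms $L_i$ have distinct zeros modulo~$v$, so at most one $L_i(P)$ fails to be a unit. Hence $p\mid v(L_i(P))$ for every~$i$.

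Proposition~\ref{P:descent}, applied to $L_1,\dots,L_\kappa$, leaves at most $c^{\#S}$ possibilities for~$P$. Since $\#S\le\#S_0+[K:\Q]\,\omega(R)$, the result follows from~\eqref{E:divisor}.
\end{proof}

\subsection{The curves on which a given point occurs}

\begin{lemma}\label{L:few curves}
Fix a class and a point $P\in\PP^1(\Q)$ with $H(P)>2X$. The number of $f$ in the class such that $(f,P)\in\calP(X)$ is $O(X^{s-\sigma+\eps})$. The implied constant depends on neither the class nor~$P$.
\end{lemma}

\begin{proof}
We may assume that $h(P)\neq0$. Choose $f_0$ in the class, and let
\[
 \calQ=\{q\in\Z[x,z]_{n-k}:(f_0+hq,P)\in\calP(X)\}.
\]
Multiplication by~$h$ is an injective linear map, so $\calQ$ lies in a cube of side $O(X)$ in $\Z[x,z]_{n-k}\simeq\Z^s$. Choose a monomial $q_0$ of degree $n-k$ with $q_0(P)\ne0$. Put $D=\lfloor X^\sigma\rfloor$, so $D\le X$ and $D^\kappa\le X^s$. Cover the cube by $O(X^s/D)$ disjoint blocks of the form $\{q+jq_0:0\le j<D\}$.

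Call $q\in\calQ$ \defi{initial} if there are integers $0=j_1<j_2<\dots<j_\kappa<D$ such that $q+j_iq_0\in\calQ$ for all~$i$. In each block, every element of~$\calQ$ other than the last $\kappa-1$ is initial. So only $O(X^s/D)$ elements of~$\calQ$ are not initial.

To each initial~$q$, attach one such tuple $(j_i)$ and the nonzero rational number
\[
 t=\frac{f(P)}{h(P)\,q_0(P)},\qquad\text{where } f=f_0+hq .
\]
For every~$i$,
\[
 \frac{t+j_i}{t}=\frac{h(P)\,(f+j_ihq_0)(P)}{h(P)\,f(P)}\in\Q^{\times p}.
\]
There are at most $D^{\kappa-1}$ tuples, and Corollary~\ref{C:pattern} allows $O(D^\eps)$ values of~$t$ for each. The value of~$t$ determines $f(P)$, which determines $f$ by Lemma~\ref{L:lattice}(b). Therefore
\[
 \#\calQ\ll X^s/D+D^{\kappa-1+\eps}\ll X^{s-\sigma+\eps}.\qedhere
\]
\end{proof}

\begin{proposition}\label{P:large}
The number of $(f,P)\in\calP(X)$ with $H(P)>2X$ is $O(X^{n+1-\sigma+\eps})$.
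\end{proposition}

\begin{proof}
Apply Lemmas \ref{L:few points} and~\ref{L:few curves} to each of the $O(X^k)$ classes, and use $k+s=n+1$.
\end{proof}

\section{The asymptotic formula and its consequences}\label{S:proofs}

\subsection{The average number of points}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put
\[
 T=X^{1/(2p(n+4))},\qquad\delta=\frac{\lambda-2}{2p(n+4)},\qquad E=X^{n+1/p-\delta}+X^{n+1-\sigma+\eps}.
\]
Then $T^{2-\lambda}=X^{-\delta}$. Since $\delta<1/(2p)$, we also have $T^{n+4}X^n\le E$.

We first count~$\calP(X)$. By Proposition~\ref{P:large}, the pairs with $H(P)>2X$ contribute $O(E)$. By Proposition~\ref{P:small}, the pairs with $T<H(P)\le2X$ contribute $O(X^{n+1/p}T^{2-\lambda})=O(E)$. For each of the $O(T^2)$ points with $H(P)\le T$, replacing $\calF(X)$ by $\calB(X)$ changes the count by $O(X^n)$, by~\eqref{E:size}. So Proposition~\ref{P:small} gives
\begin{equation}\label{E:pairs}
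 \mu\,\#\calP(X)=2^{n+1}X^{n+1/p}\sum_{H(P)\le T}\gamma_P+O(E)=2^{n+1}\gamma X^{n+1/p}+O(E).
\end{equation}

\begin{enumerate}[\upshape (a)]
\item Each pair $(f,P)\in\calP(X)$ gives exactly $\mu$ rational points of~$C_f$ with $y\ne0$, and all such points arise in this way. The other nontrivial rational points correspond to pairs $(f,P)$ with $f(P)=0$. Since $f\neq0$, such a pair has $H(P)\le X$. By Lemma~\ref{L:lattice}(a), and because $n\ge3$, their number is
\[
 O\Bigl(\sum_{H(P)\le X}\bigl(X/H(P)\bigr)^n\Bigr)=O(X^n).
\]
So the total number of nontrivial rational points is given by the right side of~\eqref{E:pairs}. Now divide by $\#\calF(X)$, using~\eqref{E:size}.

\item By the estimates above, only $O(E)$ curves have a nontrivial rational point with $y=0$ or lying above a point of height greater than~$T$. So it suffices to count the $f$ that occur in a pair $(f,P)\in\calP(X)$ with $H(P)\le T$.

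Let $P$ and $P'$ be distinct points of height at most~$T$. If both $(f,P)$ and $(f,P')$ belong to $\calP(X)$, then there are $O((XT^n)^{1/p})$ possibilities for each of $f(P)$ and $f(P')$. Prescribing these two values imposes two independent linear conditions on~$f$, which leave $O(X^{n-1})$ forms in $\calB(X)$. So there are $O(T^nX^n)$ such~$f$. Summing over $P$ and~$P'$ gives $O(T^{n+4}X^n)=O(E)$. By inclusion--exclusion, the number of $f\in\calF(X)$ for which $C_f$ has a nontrivial rational point is $\#\calP(X)+O(E)$. Now use \eqref{E:pairs} and~\eqref{E:size}.
\end{enumerate}

Finally, $\kappa(1-1/p)<3$ for every~$p$. If $n\ge k+2$, then $s\ge3$, so $\sigma>1-1/p$.
\end{proof}

\subsection{The Hasse principle}

\begin{proof}[Proof of Corollary~\ref{C:Hasse}]
Every rational point of~$C_f$ is nontrivial, so $100\%$ of the curves have no rational point, by Theorem~\ref{T:main}. It remains to find a set of positive density on which $C_f$ is everywhere locally soluble.

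Fix $P\in\PP^1(\Q)$. For each prime~$\ell$, the condition $h(P)f(P)\in\Q_\ell^{\times p}$ holds on some congruence class of forms modulo a power of~$\ell$, and it implies that $C_f(\Q_\ell)\ne\emptyset$. Likewise, $h(P)f(P)>0$ implies that $C_f(\R)\neq\emptyset$.

Now let $\ell$ be larger than a suitable constant~$\ell_0$, so that in particular $h$ is separable modulo~$\ell$. If $f$ is not divisible by~$h$ modulo~$\ell$, then the reduction of $hf$ has a simple zero, so the reduction of~$C_f$ is geometrically integral. By the Weil bound it has a smooth $\F_\ell$-point, which lifts to $C_f(\Q_\ell)$ by Hensel's lemma.

The multiples of~$h$ form a linear subspace of codimension $k\ge2$. By Ekedahl's sieve \cite[Lemmas 20 and~21]{PS99}, the forms that satisfy the chosen conditions at~$\infty$ and at the primes $\ell\le\ell_0$, and that avoid this subspace modulo every $\ell>\ell_0$, have density equal to the product of the local densities. This is a positive multiple of $\prod_{\ell>\ell_0}(1-\ell^{-k})$, so it is positive.
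\end{proof}

\subsection{Reducible forms}

\begin{proof}[Proof of Corollary~\ref{C:reducible}]
Put $n=2g+2-k$, so $n\ge k+2$. The multiples of one separable form of degree~$k$ already give $\gg X^{n+1}$ forms~$F$ of height at most~$X$.

Write each such $F$ as $hf$, with $h$ and $f$ integral and $\deg h=k$. Gelfond's inequality gives $H(h)H(f)\le c_1X$ for a constant~$c_1$ depending only on~$g$. There are $O(j^k)$ forms $h$ of height~$j$. So for $M\ge1$, the number of $F$ having a factorization with $H(h)>M$ is
\[
 O\Bigl(\sum_{M<j\le c_1X}j^k(X/j)^{n+1}\Bigr)=O(X^{n+1}M^{k-n}),
\]
with a constant depending only on~$g$. For each of the finitely many separable $h$ with $H(h)\le M$, Theorem~\ref{T:main} shows that only $o(X^{n+1})$ forms~$f$ give a curve with a nontrivial rational point. A trivial point is a Weierstrass point, and no trivial point is rational if $h$ is irreducible. Let $X\to\infty$ and then $M\to\infty$.
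\end{proof}

\section{Kummer varieties}\label{S:Kummer}

In this section the singular points of~$V$ play the role of the zeros of~$h$. We fix the values of a form at these points, and carry out one descent for a whole pencil of hypersurface sections.

\subsection{Integer values on a group of finite rank}

Corvaja and Zannier~\cite{CZ26} showed that a rational function on an abelian variety omits infinitely many integers on any finitely generated subgroup. We need a bound that is uniform in the function and in the subgroup. Uniform Mordell--Lang theorems have been applied to additive relations among the values of a function in \cite{GP21} and~\cite{HMS26}, and the following argument is of the same kind.

\begin{lemma}\label{L:shift}
Let $A$ be a simple abelian variety over~$\Qbar$, and let $\varphi$ be a nonconstant rational function on~$A$. Let $B\subseteq A\times A$ be a coset that surjects onto both factors. If $\varphi\circ\pr_1-\varphi\circ\pr_2$ is a constant~$a$ on~$B$, then $a=0$.
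\end{lemma}

\begin{proof}
The translations preserving~$\varphi$ form a proper closed subgroup of~$A$, which is therefore finite. Let $A'$ be the quotient of~$A$ by this subgroup. Then $\varphi$ descends to a function $\varphi'$ on~$A'$ that is preserved by no nonzero translation.

Let $q_1,q_2\colon B\to A'$ be the surjections induced by the projections. Let $B_0$ be the abelian variety of which $B$ is a translate, and let $\psi_i\colon B_0\to A'$ be the homomorphism underlying~$q_i$. The translations in~$B_0$ that preserve $\varphi'\circ q_i$ are exactly those in $\ker\psi_i$. The two functions $\varphi'\circ q_i$ differ by a constant, so $\ker\psi_1=\ker\psi_2$. Hence $q_1=\tau\circ q_2$ for an automorphism~$\tau$ of the variety~$A'$, and $\varphi'\circ\tau=\varphi'+a$.

It follows that $\tau$ preserves the polar divisor of~$\varphi'$. This divisor is ample, because $A'$ is simple. A polarized abelian variety has a finite automorphism group, so some power of~$\tau$ is a translation. A translation that preserves an ample divisor has finite order. Thus $\tau^j$ is the identity for some $j\ge1$, and $ja=0$.
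\end{proof}

\begin{proposition}\label{P:values}
Let $A$ be a simple abelian variety over~$\Qbar$ with an ample line bundle~$\calL$. There is a constant $c=c(A,\calL)$ with the following property. Let $s_0$ and $s_1$ be nonzero sections of~$\calL$ such that $\varphi=s_0/s_1$ is nonconstant. Let $\Gamma\subseteq A(\Qbar)$ be a subgroup of finite rank, and let $X\ge1$. Then at most $c^{\,1+\rk\Gamma}X^{1/2}$ integers in $[-X,X]$ have the form $\varphi(P)$ with $P\in\Gamma$ and $s_1(P)\ne0$.
\end{proposition}

\begin{proof}
Let $I$ be the set of these integers, and let $U\subset A$ be the open set on which $s_1\ne0$. For a nonzero integer~$a$, let $W_a\subset A\times A$ be the zero locus of the section
\[
 s_0\boxtimes s_1-s_1\boxtimes s_0-a\,s_1\boxtimes s_1
\]
of $\calL\boxtimes\calL$. This section is nonzero, as one sees on the diagonal. So the number and the degrees of the components of~$W_a$ are bounded in terms of $(A,\calL)$. By Theorem~\ref{T:GGK}, the points of $\Gamma\times\Gamma$ on~$W_a$ are covered by at most $c_2^{\,1+\rk\Gamma}$ cosets $B\subseteq W_a$, where $c_2=c_2(A,\calL)$.

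If such a coset $B$ meets $U\times U$, then $\varphi\circ\pr_1-\varphi\circ\pr_2=a$ on~$B$. Suppose that $\varphi\circ\pr_1$ is nonconstant on~$B$. Then both projections of~$B$ have positive dimension, so both are surjective, and this contradicts Lemma~\ref{L:shift}. So each coset accounts for at most one pair $(t,t')\in I^2$ with $t-t'=a$. Summing over $0<|a|\le2X$ gives $\#I\,(\#I-1)\le4Xc_2^{\,1+\rk\Gamma}$.
\end{proof}

\subsection{Hypersurface sections}

\begin{proof}[Proof of Theorem~\ref{T:Kummer}]
Let $\pi\colon A\to V$ be the quotient map. Let $Z=\pi(A[2])$ and $K=\Q(A[2])$. Let $M=\binom{N+m}{m}$ be the number of coefficients of a form of degree~$m$. We must show that $O(X^{M-1/2+\eps})$ integral forms $F$ of height at most~$X$ have a zero in $V(\Q)$.

\medskip
\noindent\emph{Step 1: Reduction to pencils.}
Choose homogeneous coordinates in the ring of integers of~$K$ for each point $z\in Z(K)$, and put
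\[
 R(F)=\prod_{z\in Z(K)}N_{K/\Q}\,F(z).
\]
This is a nonzero polynomial over~$\Z$ in the coefficients of~$F$. So we may discard the $O(X^{M-1})$ forms with $R(F)=0$.

Fix finitely many nonzero integral forms of degree~$m$ whose common zero set on~$V$ is~$Z$. If $R(F)\ne0$, then a zero of~$F$ in $V(\Q)$ lies outside~$Z$, so one of these forms does not vanish there. It therefore suffices to fix one of them, say~$G$, and to count the forms $F$ with $R(F)\neq0$ that have a zero $x\in V(\Q)$ with $G(x)\ne0$.

The forms of height at most~$X$ lie in $O(X^{M-1})$ progressions $\{F_0-tG:t\in\Z,\ |t|\le2X\}$ with $H(F_0)\le X$. Since $G$ vanishes on~$Z$, the function $R$ is constant on each progression. Fix $F_0$ with $R(F_0)\neq0$. It suffices to show that $O(X^{1/2+\eps})$ values of~$t$ occur.

\medskip
\noindent\emph{Step 2: Descent.}
The map $\pi$ is finite \'etale of degree~$2$ over $V-Z$. Choose a finite set $S_0$ of primes, containing~$2$ and depending only on $A$ and the embedding of~$V$, such that the following hold away from~$S_0$: the abelian variety $A$ has good reduction, and $\pi$ extends to a finite \'etale cover of the complement of the closure of~$Z$ in the closure of~$V$ in~$\PP^N_\Z$. Let $S$ be the union of $S_0$ and the set of primes dividing $R(F_0)$.

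Suppose that $F=F_0-tG$ vanishes at $x\in V(\Q)$. If $x$ meets the closure of~$Z$ modulo a prime~$\ell$, then some $F(z)$ is divisible by a prime of~$K$ above~$\ell$, so $\ell$ divides $R(F)=R(F_0)$. Hence the fibre $\pi^{-1}(x)$ is unramified at every prime outside~$S$. So $x=\pi(P)$ for some $P\in A(\Q(\sqrt d))$, where $d$ is a squarefree integer all of whose prime factors lie in~$S$. There are $2^{\#S+1}$ such~$d$.

The quadratic twist $A^d$ has good reduction outside~$S$, and its $2$-torsion is $K$-rational. Let $S_K$ be the set of places of~$K$ above $S\cup\{\infty\}$. Descent by~$2$ embeds $A^d(K)/2A^d(K)$ in $K(S_K,2)^{2\dim A}$. By~\eqref{E:KSp},
\[
 \rk A(\Q(\sqrt d))\le\rk A(K)+\rk A^d(K)\ll\#S .
\]

\medskip
\noindent\emph{Step 3: Counting.}
We may assume that $G$ does not vanish identically on~$V$. The function $\varphi=(F_0/G)\circ\pi$ is a ratio of sections of the fixed ample line bundle $\pi^*\mathcal O(m)$. It is nonconstant, since $G$ vanishes on~$Z$ and $F_0$ does not. If $F_0-tG$ vanishes at $x=\pi(P)$ and $G(x)\ne0$, then $t=\varphi(P)$.

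Apply Proposition~\ref{P:values} to $\Gamma=A(\Q(\sqrt d))$ for each of the integers $d$ in Step~2. The number of values of~$t$ is at most $c_3^{\#S}X^{1/2}$, where $c_3$ does not depend on~$F_0$. Since $|R(F_0)|$ is bounded by a fixed power of~$X$, this is $O(X^{1/2+\eps})$ by~\eqref{E:divisor}.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}[Curves of genus~$5$ violating the Hasse principle]
Consider the curves
\[
 y^2=(x^5-2z^5)\,f(x,z),\qquad\deg f=7 .
\]
They fill out a locus of codimension~$2$ in the moduli space of hyperelliptic curves of genus~$5$. Among the forms $f$ of height at most~$X$, there are $\gg X^8$ for which the curve is everywhere locally soluble. The number for which it has a rational point is asymptotic to $2^7\gamma X^{15/2}$. The points $(1:0)$ and $(0:1)$ contribute $1$ and $1/\sqrt2$ to~$\gamma$.
\end{example}

\begin{example}[Cyclic covers with three marked branch points]
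When $p\ge5$, we may take $k=3$, which places no restriction on the moduli of the cover. For instance, every curve $y^5=F(x,z)$ over~$\Qbar$, with $F$ separable of degree~$10$, can be put in the form
\[
 y^5=xz(x-z)\,f(x,z),\qquad\deg f=7 .
\]
These curves have genus~$16$. The proportion of $f\in\calF(X)$ for which the curve has a rational point other than the three obvious ones is asymptotic to $\gamma X^{-4/5}$.
\end{example}

\begin{example}[Curves on a Kummer quartic]
Let $A$ be the Jacobian of a genus-$2$ curve over~$\Q$, and suppose that $A$ is geometrically simple. Then $V$ is a quartic surface in~$\PP^3$ whose singular locus is the image of $A[2]$ \cite[Chapter~3]{CF96}. The partial derivatives of the quartic are cubic forms that cut out this locus, so Theorem~\ref{T:Kummer} applies for every $m\ge3$. Thus $100\%$ of the sections of~$V$ by surfaces of degree~$m$ have no rational point. The smooth sections are curves of genus $2m^2+1$. In contrast, $V(\Q)$ is Zariski dense in~$V$ as soon as one quadratic twist of~$A$ has positive rank.
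\end{example}

\end{document}
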